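\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\bA}{\mathbf A}
\newcommand{\ol}{\chi_{\mathrm{OL}}}

\title{Online competitive colorings of all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is a function $f$ and a single online algorithm that colors every graph $G$ with at most $f(\ol(G))$ colors. Here $\ol(G)$ is the number of colors needed by the best online algorithm designed for $G$ alone. This solves a problem that goes back to Gy\'arf\'as, Kir\'aly and Lehel and was open even for bipartite graphs. We also characterize, by forbidden induced subgraphs, the hereditary classes that can be colored online with a bounded number of colors. On every other hereditary class $\Omega(\log N)$ colors are needed for graphs with $N$ vertices.
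\end{abstract}

\section{Introduction}

An online coloring algorithm receives the vertices of a graph one at a time, and has to color each of them before it sees the next. The chromatic number is too strong a benchmark for such algorithms, since already on forests they can be forced to use arbitrarily many colors \cite{Bean,GL88}. Gy\'arf\'as, Kir\'aly and Lehel \cite{GKL} therefore proposed to compare an algorithm with the best online algorithm that knows the graph in advance, but not the order of its vertices. We show that in this sense one algorithm performs well on all graphs.

We first give the definitions needed to state the results. Graphs are finite and simple, and $N(v)$ is the set of neighbors of $v$. Two vertex sets are \emph{complete} (resp.\ \emph{anticomplete}) to each other if they are disjoint and all (resp.\ none) of the possible edges between them are present. A class of graphs is \emph{hereditary} if it is closed under taking induced subgraphs.

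\begin{definition}
An \emph{input} is a graph with an ordering $v_1,\ldots,v_t$ of its vertices. An \emph{online algorithm} $\A$ properly colors every input so that the color of $v_i$ depends only on the input induced by $v_1,\ldots,v_i$. Let $\chi_\A(G)$ be the largest number of colors that $\A$ uses on an ordering of $G$. The \emph{online chromatic number} of $G$ is $\ol(G)=\min_\A\chi_\A(G)$.

A class of graphs is \emph{online colorable} if $\chi_\A$ is bounded on it for some $\A$. An algorithm $\A$ is \emph{online competitive} on a class if there is a function $f$ such that $\chi_\A(G)\le f(\ol(G))$ for every $G$ in the class.
\end{definition}

\begin{definition}
A sequence $B_0,\ldots,B_j$ of rooted graphs is \emph{binomial} if $B_0$ is a single vertex and, for $i\ge1$, the graph $B_i$ is obtained as follows. Take pairwise anticomplete copies of $B_0,\ldots,B_{i-1}$. Add a new root that is adjacent to their roots and to an arbitrary set of their other vertices. We call $B_j$ a \emph{binomial graph of rank $j$}.

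The class $\C(n,\kappa)$ consists of the graphs that have clique number at most $\kappa$ and no induced binomial graph of rank $n$.
\end{definition}

A binomial graph of rank $j$ has $2^j$ vertices, all within distance $j$ of the root.

\begin{example}
If the optional edges are never added, we get the usual binomial trees. If they are always added, then $B_j$ contains a clique of size $j+1$. If each new root is joined exactly to the vertices at odd depth below it, we get bipartite graphs of diameter at most $3$.
\end{example}

Online competitive algorithms have been known only for special classes. First-Fit is online competitive on forests \cite{GL90} and on graphs of girth at least five \cite{GKL}. Kierstead, Penrice and Trotter \cite{KPT} showed that if a tree of radius two is forbidden as an induced subgraph, then the number of colors can even be bounded in terms of the clique number. No such bound holds for $P_6$-free bipartite graphs \cite{GL88}. Nevertheless, Broersma, Capponi and Paulusma \cite{BCP} found an online competitive algorithm for $P_7$-free bipartite graphs, and Micek and Wiechert \cite{MW} found one for $P_9$-free bipartite graphs. The existence of such an algorithm for all bipartite graphs, and for all graphs, is stated as an open problem in \cite{MW}. Theorem~\ref{competitive} answers both questions affirmatively.

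The reason is that cliques and binomial graphs are the only obstructions to online coloring. Theorem~\ref{lower} shows that binomial graphs of large rank have large online chromatic number. Our main result, Theorem~\ref{upper}, says that every class $\C(n,\kappa)$ is online colorable. Together they also give Corollary~\ref{gap}: on a hereditary class the optimal number of colors is either bounded or at least logarithmic. The proof of Theorem~\ref{upper}, given in Section~\ref{main}, is by contradiction and yields no explicit bound on $f$.

The corresponding offline problem is the Gy\'arf\'as--Sumner conjecture, according to which forbidding a clique and an induced tree bounds the chromatic number (see \cite{SS}). A proof of it was recently announced by Steiner \cite{Steiner}. We do not use this result, and its literal online version is false because of the $P_6$-free graphs mentioned above. From that area we take the idea of greedily selecting bounded subgraphs with complete pairs, called templates, and grouping the other vertices around them. It comes from Gy\'arf\'as, Szemer\'edi and Tuza \cite{GST} and Kierstead and Penrice \cite{KP}, and was used online in \cite{KPT}. We apply it repeatedly, each time with a more demanding notion of when a part of a template is large.

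\section{Online coloring binomial graphs and hereditary classes}

\subsection{Online coloring binomial graphs}

We begin with the lower bound.

\begin{theorem}\label{lower}
Let $G$ contain an induced binomial graph of rank $2^k-1$. Then for every online algorithm there is an ordering of $G$ in which the first $2^k-1$ vertices receive at least $k$ colors.
\end{theorem}

The adversary follows the classical strategy for forests \cite{Bean,GL88}. We present it by comparing the outcomes of two runs, as Keszegh, Lemons and P\'alv\"olgyi do for wedges \cite[Lemma~1]{KLP}.

\begin{proof}
Let $n=2^k-1$, and let $B_0,\ldots,B_n$ be a binomial sequence with $B_n$ induced in $G$. Number the presented vertices $0,1,\ldots$, and call the last vertex of a component its \emph{top}. We maintain an embedding of the component with top $t$ as an induced subgraph of $B_t$, with $t$ at the root.

A new vertex $t$ may \emph{adopt} any set of current components. To do this, place each adopted component, with top $u$ say, in the copy of $B_u$ inside $B_t$. Place $t$ at the root and give it the edges prescribed by $B_t$. Then $t$ is adjacent to the tops of the adopted components. As long as at most $n$ vertices have been presented, the whole graph embeds in $B_n$ in the same way. Hence the presentation can be completed to an ordering of $G$.

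We show by induction on $i$ that at most $2^i-1$ new vertices, with no edges to earlier ones, suffice to create $i$ components whose tops have distinct colors. For $i=1$ this is clear. For $i+1$, run the strategy for $i$ twice. If the two sets of $i$ colors differ, we are done. Otherwise add a vertex that adopts the $i$ components of the second run. Its color differs from the colors of the $i$ tops of the first run.
\end{proof}

\subsection{Online coloring hereditary classes}

The following converse is proved in Section~\ref{main}.

\begin{theorem}\label{upper}
For all positive integers $n$ and $\kappa$, the class $\C(n,\kappa)$ is online colorable.
\end{theorem}

We first derive its consequences.

\begin{theorem}\label{competitive}
There is an online competitive algorithm for the class of all graphs.
\end{theorem}

\begin{proof}
The classes $\C_k=\C(2^{k+1}-1,k)$ increase with $k$. By Theorem~\ref{lower}, $\ol(G)\le k$ implies $G\in\C_k$. By Theorem~\ref{upper}, some algorithm $\A_k$ uses at most $c_k$ colors on $\C_k$. Give these algorithms disjoint palettes. When a vertex arrives, pass it to $\A_k$ for the least $k$ such that the current graph is in $\C_k$. The vertices passed to $\A_k$ induce a graph in $\C_k$. So we use at most $c_1+\dots+c_{\ol(G)}$ colors on $G$.
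\end{proof}

\begin{corollary}\label{gap}
For a hereditary class the following are equivalent.
\begin{enumerate}
\item It is online colorable.
\item Its members have bounded online chromatic number.
\item It is contained in some $\C(n,\kappa)$.
\end{enumerate}
If these fail, then for every $N$ every online algorithm uses at least $\lfloor\log_2(N+1)\rfloor$ colors on some member with at most $N$ vertices.
\end{corollary}

\begin{proof}
The first condition clearly implies the second, and the third implies the first by Theorem~\ref{upper}. If the third fails, then the class contains all complete graphs or binomial graphs of every rank. By Theorem~\ref{lower}, the second condition then fails and the lower bound holds.
\end{proof}

The logarithmic bound is tight up to one color, as First-Fit uses at most $\lfloor\log_2N\rfloor+1$ colors on forests.

\section{Online coloring graphs without large binomial subgraphs}\label{main}

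In this section we prove Theorem~\ref{upper}. We may assume that $n\ge2$. We use induction on $\kappa$, the case $\kappa=1$ being trivial. Suppose for a contradiction that $\C(n,\kappa-1)$ is online colorable but $\C(n,\kappa)$ is not. From now on all inputs belong to $\C(n,\kappa)$.

\subsection{Heavy sets}

We will work with sets of vertices that change as the vertices arrive. Formally, a \emph{rule} $X$ assigns to every input a set of its vertices. The rule that takes all vertices is denoted by $V$, and set operations on rules are performed input by input. We regard an input as a moment in time and its initial segments as earlier moments. Thus ``at some time'' means for some input, and ``always'' means for every input. All arbitrary choices in the procedures below are made in a fixed deterministic way, so that these procedures define rules.

\begin{definition}
A \emph{growing set} is a rule that no vertex ever leaves. It is \emph{easy} if it is covered by finitely many growing sets, each of which is always independent.
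\end{definition}

The set $V$ is not easy. Otherwise we could color each vertex on arrival by an independent growing set that contains it. By Zorn's lemma there is a maximal family of growing sets that contains $V$, is closed under finite intersections, and has no easy member. Fix such a family.

\begin{definition}
The members of this family are \emph{heavy}, and the other growing sets are \emph{light}. A rule is \emph{typical} if it is of the form $Y\setminus D$ with $Y$ heavy and $D$ light.
\end{definition}

By maximality, a growing set $D$ is light if and only if $D\cap Y$ is easy for some heavy $Y$. Hence growing subsets and finite unions of light sets are light. It follows that finite intersections of typical sets are typical, and that every typical set is nonempty at some time. Heavy sets are typical, as the empty set is light.

\begin{lemma}\label{constant}
Suppose that the vertices of a heavy set $Y$ always carry values from a fixed finite set, and that the value of a vertex changes at most $c$ times, for a constant $c$. Then there is a typical subset of $Y$ on which only one value ever occurs. If $c=0$, this subset can be chosen heavy.
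\end{lemma}

\begin{proof}
The history of a vertex is the sequence of the successive values it has had so far. For a sequence $w$, the vertices whose history begins with $w$ form a growing set $Y_w$. Some $Y_w$ with $w$ of length one is heavy, which settles the case $c=0$. In general, take a longest $w$ with $Y_w$ heavy, and remove from $Y_w$ the light sets that belong to the one-term extensions of $w$.
\end{proof}

\begin{lemma}\label{buffer}
Let $X=Y_0\setminus D_0$ with $Y_0$ heavy and $D_0$ light, and let $d\ge1$. There are a heavy $Y\subseteq Y_0$ and a typical $X'\subseteq Y$ with the following property. At all times, every path of length at most $d$ that starts in $X'$ and lies in $Y$ is contained in $X$.
\end{lemma}

\begin{proof}
For a growing set $S$, let $N(S)$ be the growing set of vertices that have a neighbor in $S$. Suppose that a heavy $Y_i$ and a light $D_i$ are given. Choose a heavy $Y'\subseteq Y_i$ such that $D_i\cap Y'$ is covered by independent growing sets $S_1,\ldots,S_c$. Let $Y_{i+1}$ be the intersection of $Y'$ with those sets $N(S_a)$ that are heavy. Since $S_a$ is disjoint from $N(S_a)$, the set $D_i\cap Y_{i+1}$ is covered by those $S_a$ for which $N(S_a)$ is light. Therefore $D_{i+1}=D_i\cup N(D_i\cap Y_{i+1})$ is light.

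A path of length at most $d$ in $Y_d$ that meets $D_0$ is contained in $D_d$. So we can take $Y=Y_d$ and $X'=Y_d\setminus D_d$.
\end{proof}

\subsection{Scales}

We need a flexible notion of largeness for sets of $m$-tuples of vertices. The \emph{head} of a tuple is its first entry. The other entries will record where binomial graphs rooted at the head can be found. \emph{Layer $i$} of a set $\Phi$ of tuples is the set of their $i$-th entries, and the \emph{support} of $\Phi$ is the union of its layers.

\begin{definition}
A \emph{scale} on $m$-tuples specifies, at each time and for each integer $K\ge1$, which sets of $m$-tuples of vertices are \emph{$K$-large}. We require the following, for some functions $s$ and $r$ that do not depend on the input.
\begin{description}
\item[(S1)] A $K$-large set is $k$-large for $k\le K$. It stays $K$-large when it is enlarged and when time passes.
\item[(S2)] Every layer of a $K$-large set has at least $K$ vertices.
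\item[(S3)] Every $K$-large set has a $K$-large subset of size at most $s(K)$.
\item[(S4)] If an $r(K,q)$-large set is split into $q$ parts, then one part is $K$-large.
\end{description}
A set $P$ of vertices is \emph{$K$-large} if the set of all tuples with head in $P$ is $K$-large.
\end{definition}

Large sets of vertices also satisfy (S1)--(S4), with the same $s$ and $r$. The next lemma is a standard Ramsey argument.

\begin{lemma}\label{ramsey}
For every scale, every $K\ge2$ and every $M$ there is a $K'\ge K$ with the following property. Suppose that, for $a=1,\ldots,M$, the set $\Phi_a$ was $K'$-large at some moment $t_a$ of the presentation of an input. Then there are subsets $\Phi'_a\subseteq\Phi_a$, with $\Phi'_a$ being $K$-large at time $t_a$, such that for $a\ne b$ every layer of $\Phi'_a$ is either complete or anticomplete to every layer of $\Phi'_b$.
\end{lemma}

\begin{proof}
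It is enough to treat two sets, as we can then handle the pairs one after the other. The \emph{relation} of two tuples records, for each of the $m^2$ pairs of entries, whether they are equal, adjacent, or neither. Let $q=3^{m^2}$ and $K_1=r(K,q)$. Shrink $\Phi_1$ to a $K_1$-large set of at most $s(K_1)$ tuples. If $K'\ge r(K,q^{s(K_1)})$, then $\Phi_2$ has a $K$-large subset $\Phi'_2$ whose members all have the same relations to these tuples. Next choose a $K$-large $\Phi'_1$ whose members all have the same relation to the members of $\Phi'_2$. This relation contains no equality, by (S2).
\end{proof}

\begin{definition}
\hfill
\begin{itemize}
\item A scale is \emph{rich} if for every heavy $Y$ and every $K$, the growing set $\{z: N(z)\cap Y\text{ is $K$-large}\}$ is heavy.
\item A scale is \emph{sparse} if there are a typical $X$ and a $K$ for which the following always holds. If $\Phi$ and $\Phi'$ are $K$-large with all heads in $X$, and layer $i$ of $\Phi$ is complete to layer $i'$ of $\Phi'$, then $i=i'=1$.
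\item A scale \emph{carries} a binomial sequence $B_0,\ldots,B_j$ if there are a typical $X$, a $K$, and maps $\gamma_i\colon V(B_i)\to\{1,\ldots,m\}$ sending the roots to $1$, for which the following always holds. For every $K$-large $\Phi$ with all heads in $X$ and every $i\le j$, there is an induced copy of $B_i$ in which each vertex $x$ lies in layer $\gamma_i(x)$ of $\Phi$.
\end{itemize}
\end{definition}

Theorem~\ref{upper} reduces to the following statement.

\begin{lemma}\label{step}
If some rich sparse scale carries $B_0,\ldots,B_j$, then some rich sparse scale carries a binomial sequence $B_0,\ldots,B_{j+1}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{upper} from Lemma~\ref{step}]
Start with $m=1$, and call a set $K$-large if it has at least $K$ elements. This scale is sparse and carries $B_0$. To see that it is rich, suppose that $Y$ is heavy and $D=\{z:|N(z)\cap Y|\ge K\}$ is light. Choose a heavy $Y'\subseteq Y$ with $D\cap Y'$ easy. A vertex that is outside $D$ when it enters $Y'$ has fewer than $K$ neighbors in $Y'$ at that moment. Such vertices can be colored greedily with $K$ colors as they enter. Hence $Y'$ is easy, a contradiction.

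After $n$ applications of Lemma~\ref{step} we have a rich scale that carries some $B_0,\ldots,B_n$, with witnesses $X$ and $K$. Apply Lemma~\ref{buffer} to $X$ with $d=1$. By richness, at some time there is a $z\in X'$ for which $N(z)\cap Y$ is $K$-large. This set lies in $X$. So the input contains an induced $B_n$, contrary to the definition of $\C(n,\kappa)$.
\end{proof}

\subsection{Templates}

A scale $\nu$ \emph{refines} a scale $\mu$ on tuples of the same length if every set that is $K$-large for $\nu$ is $K$-large for $\mu$. A refinement of a sparse scale is sparse, and a refinement carries every sequence that the original scale carries.

\begin{definition}
Let $\mu$ be a scale and $\bA=(A_0,\ldots,A_p)$ a binomial sequence. A \emph{blow-up} of $A_i$ assigns a set of vertices, called a \emph{node}, to each vertex of $A_i$. The nodes of adjacent vertices must be complete, and those of distinct non-adjacent vertices anticomplete.

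A \emph{$K$-template} for $(\mu,\bA)$ consists of blow-ups of $A_0,\ldots,A_p$ in which all nodes are $K$-large and all roots have the same node, the \emph{root node}. There is no other condition between different blow-ups.
\end{definition}

A template can exist only if $p<n$, and then it has fewer than $2^n$ nodes. Replacing its nodes by $k$-large subsets gives a $k$-template. When we treat a template as a set of vertices, we mean the union of its nodes.

\begin{lemma}\label{refine}
Every rich scale has a rich refinement $\lambda$ for which there is a binomial sequence $\bA=(A_0,\ldots,A_p)$ with the following properties. Here largeness and templates refer to $\lambda$ and $\bA$.
\begin{itemize}
\item[(a)] For every $K$, every typical set contains a $K$-template at some time.
\item[(b)] There are a typical $X_0$ and a $K_0$ such that $X_0$ never contains sets $W,S_0,\ldots,S_p$, where $W$ is $K_0$-large, the $S_i$ are the root nodes of pairwise anticomplete $K_0$-templates, and $W$ is complete to every $S_i$.
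\end{itemize}
\end{lemma}

\begin{proof}
We use two ways to refine a scale $\mu$.
\begin{itemize}
\item For a heavy $Y$, a set is $K$-large for $\mu|Y$ if its tuples with head in $Y$ form a $K$-large set for $\mu$. If $\mu$ is rich, then so is $\mu|Y$.
\item A set is $K$-large for $\mu[\bA]$ if it has a subset that is $K$-large for $\mu$ and whose first layer is the root node of a $K$-template for $(\mu,\bA)$. Thus a set of vertices is $K$-large for $\mu[\bA]$ exactly if it contains such a root node.
\end{itemize}
Both inherit (S1)--(S4) from $\mu$.

Let $\sigma(\mu)$ be the set of sequences $\bA$, up to isomorphism, for which $\mu[\bA]$ is rich. This set is finite, because $p<n$. If $\mu$ is rich, it contains the one-term sequence. If $\nu$ refines $\mu$, then $\sigma(\nu)\subseteq\sigma(\mu)$. Choose a rich refinement $\nu$ of the given scale with $\sigma(\nu)$ minimal. Then all rich refinements of $\nu$ have the same value of $\sigma$. Let $\bA$ be a longest sequence in $\sigma(\nu)$, and put $\lambda=\nu[\bA]$.

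To prove (a), let $X$ be typical and apply Lemma~\ref{buffer} with $d=n$. The scale $\lambda|Y$ is a rich refinement of $\nu$, so $(\lambda|Y)[\bA]$ is rich. Hence at some time a vertex $z\in X'$ is complete to the root node of a $K$-template for $(\lambda|Y,\bA)$. Intersect its nodes with $Y$. We get a $K$-template for $(\lambda,\bA)$ whose vertices are all joined to $z$ by paths of length at most $n$ in $Y$. This template lies in $X$.

To prove (b), note that $\nu[\bA']$ is not rich for any of the finitely many one-term extensions $\bA'$ of $\bA$. So there are a heavy $Y$ and a $K\ge2$ for which
$$D=\{z: N(z)\cap Y\text{ is $K$-large for some }\nu[\bA']\}$$
is light. Let $X_0=Y\setminus D$, and let $K_0$ be given by Lemma~\ref{ramsey} for $\nu$, $K$ and $M=2^n$.

Suppose that $X_0$ contains $W,S_0,\ldots,S_p$ as in (b). By the definition of $\lambda$, the set $W$ contains the root node $S$ of a $K_0$-template for $(\nu,\bA)$. For each $i$, take the blow-up of $A_i$ from the template of $S_i$. Its nodes are $K_0$-large for $\nu$ as well. Apply Lemma~\ref{ramsey} for $\nu$ to $S$ and all these nodes. The resulting subsets form a blow-up of a graph $A_{p+1}$ that extends $\bA$ to a binomial sequence $\bA'$, with root node $S'\subseteq S$. The set $S'$ is also the root node of blow-ups of $A_0,\ldots,A_p$, so it is $K$-large for $\nu[\bA']$. Since $S'\subseteq Y$ is complete to $S_0$, we get $S_0\subseteq D$, a contradiction.
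\end{proof}

For the rest of the proof we fix $\lambda$ and $\bA$ given by Lemma~\ref{refine} for the scale in the hypothesis of Lemma~\ref{step}. Unless stated otherwise, largeness, templates, $s$ and $r$ refer to them.

\begin{definition}
Let $Y$ be heavy, and let $P$ and $Z$ be sets of vertices at some time. We say that $P$ is \emph{$(0,K)$-linked to $Z$ in $Y$} if $P$ is the root node of a $K$-template contained in $Z\cap Y$. For $\ell\ge1$, it is \emph{$(\ell,K)$-linked to $Z$ in $Y$} if it is a $K$-large subset of $Y$ and, for every $v\in P$, some subset of $N(v)$ is $(\ell-1,K)$-linked to $Z$ in $Y$.

Let $D(\ell,K,Y)$ be the growing set of vertices $z$ for which there are pairwise anticomplete sets $Z_1,\ldots,Z_K$ and sets $P_1,\ldots,P_K\subseteq N(z)$ such that each $P_a$ is $(\ell,K)$-linked to $Z_a$ in $Y$. We call $\ell$ \emph{frequent} if $D(\ell,K,Y)$ is heavy for every heavy $Y$ and every $K$.
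\end{definition}

For $k\le K$, a $k$-large subset of an $(\ell,K)$-linked set is $(\ell,k)$-linked. The next lemma is the only place where we use the induction hypothesis on $\kappa$.

\begin{lemma}\label{frequent}
If $p\ge1$, then some $\ell$ with $1\le\ell\le n+2$ is frequent.
\end{lemma}

\begin{proof}
Suppose not. Then there are a heavy $Y_0$ and a $K\ge2$ such that
$$D=\bigcup_{\ell=1}^{n+2}D(\ell,K,Y_0)$$
is light. By Lemma~\ref{buffer} there are a heavy $Y\subseteq Y_0$ and a typical $X'\subseteq Y$ such that the vertices of $X'$ and their neighbors in $Y$ are outside $D$. Let $K'$ be given by Lemma~\ref{ramsey} for $K$ and $M=2^nKs(K)$, and put $b=2^ns(K')$. By (S3), every $K'$-template contains one with at most $b$ vertices.

\medskip\noindent\emph{Selecting templates.}
A vertex $v$ is \emph{attached} to a template if $N(v)$ contains a $K$-large subset of one of its nodes. After each arrival we repeat the following as long as possible: select a $K'$-template in $Y$ with at most $b$ vertices, none of which is attached to a template selected before. Since $p\ge1$, every node is complete to another node. So the vertices of a selected template are attached to it, and the selected templates are pairwise disjoint.

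Let $U$ be the growing set of vertices of $Y$ that are attached to a selected template. The set $Y\setminus U$ never contains a $K'$-template, so $U$ is heavy by Lemma~\ref{refine}(a).

When a vertex $v$ enters $U$, we fix the following once and for all:
\begin{itemize}
\item a selected template $T(v)$ and a $K$-large set $R(v)\subseteq N(v)$ contained in one of its nodes;
\item a vertex $\pi(v)\in R(v)$, the \emph{pin} of $v$;
\item the length $h(v)\in\{1,\ldots,n\}$ of a walk from this node to the root node of $T(v)$ in which consecutive nodes are complete. For the root node itself we use a walk of length $2$.
\end{itemize}
Note that $\pi(v)$ determines $T(v)$.

The vertices with a given pin lie in its neighborhood, so they induce a graph in $\C(n,\kappa-1)$. Color them online, in the order in which they enter $U$, using the same finite palette for all pins. By Lemma~\ref{constant} there is a heavy $U'\subseteq U$ on which this color is constant and $h(v)$ has a constant value $h$. In particular, adjacent vertices of $U'$ have different pins.

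\medskip\noindent\emph{Claim.} Let $Q_1,\ldots,Q_K\subseteq U'$ be $K$-large sets of size at most $s(K)$ such that the families $\{T(v):v\in Q_a\}$ are pairwise disjoint. Then there are pairwise anticomplete sets $Z_a$ such that each $Q_a$ is $(h+1,K)$-linked to $Z_a$ in $Y$.

\medskip
Indeed, at most $Ks(K)$ templates are involved. Apply Lemma~\ref{ramsey} to all their nodes, each taken at the time when its template was selected. Suppose that a shrunken node of $T$ is complete to a shrunken node of a template $T'$ selected after $T$. Then the vertices of the latter node were attached to $T$ when $T'$ was selected, which is impossible. So the shrunken templates are pairwise anticomplete. Let $Z_a$ be the union of those that belong to $Q_a$. For $v\in Q_a$, take the walk of length $h$ in $T(v)$, and replace its first node by $R(v)$ and its last node by the shrunken root node. This shows that $R(v)$ is $(h,K)$-linked to $Z_a$ in $Y$, and the claim follows.

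\medskip\noindent\emph{Coloring the pins.}
Two vertices $x$ and $y$ \emph{conflict} if $U'$ contains $K$-large sets $P$ and $Q$, complete to each other, such that all vertices of $P$ have pin $x$ and all vertices of $Q$ have pin $y$. Then $x\ne y$, and the conflict persists at all later times.

A vertex $x\notin D$ conflicts with fewer than $bK$ vertices. Otherwise $K$ of these lie in distinct selected templates. Let $(P_a,Q_a)$ be the pairs that witness these $K$ conflicts, with $|Q_a|\le s(K)$. By the claim, the sets $P_a\subseteq N(x)$ are $(h+2,K)$-linked in $Y$ to pairwise anticomplete sets. This gives $x\in D$.

We build an auxiliary graph by joining two vertices as soon as they conflict, provided that both are outside $D$ at that moment. Its degrees are always less than $bK$. We maintain a proper $bK$-coloring of it by greedily recoloring an end of each new edge. Every vertex is recolored at most $bK$ times. By Lemma~\ref{constant} there is a typical $X\subseteq X'\cap U'$ on which the color of the pin is constant. The pins of the vertices of $X$ are outside $D$ and have the same color, so no two of them conflict.

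\medskip\noindent\emph{Finding a conflict.}
By Lemma~\ref{refine}(a), at some time $X$ contains two sets $P$ and $Q$ that are complete to each other and $r(K,q)$-large, where $q=bKs(K)+1$. We show that $P$ has a $K$-large subset with a common pin.

If not, we can choose sets $Q_1,\ldots,Q_K\subseteq P$ as in the claim, one after the other. Indeed, the templates of the sets chosen so far have fewer than $q$ vertices in total. Split $P$ into one part for each of these possible pins and one part for the remaining vertices. By (S4) the last part is $K$-large, and by (S3) it contains the next set. By the claim, every vertex of $Q$ now belongs to $D(h+1,K,Y)\subseteq D$, contrary to $Q\subseteq X'$.

By symmetry, $Q$ also has a $K$-large subset with a common pin. These two pins conflict, a contradiction.
\end{proof}

\subsection{Fans}

We now find large sets whose vertices have large sets of neighbors, such that no large set is complete to all these neighbors. They will allow us to add a level to the binomial graphs and keep the scale sparse.

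If $p\ge1$, let $\ell$ be the least positive frequent number. If $\ell\ge2$, choose a heavy $Y_1$ and a $K_1$ such that $D(\ell-1,K_1,Y_1)$ is light. If $\ell=1$, let $Y_1=V$.

\begin{definition}
A \emph{$K$-fan} consists of $K$-large sets of vertices $P_1,\ldots,P_K$, not necessarily distinct, and a $K$-large set $Q_{a,v}\subseteq N(v)$ for every $a$ and every $v\in P_a$. If $p\ge1$, we also require that there are pairwise anticomplete sets $Z_1,\ldots,Z_K$ such that every $Q_{a,v}$ is $(\ell-1,K)$-linked to $Z_a$ in $Y_1$. The fan is \emph{in} $Y$ if all sets $P_a$ and $Q_{a,v}$ are contained in $Y$.
\end{definition}

A $K$-fan remains one at all later times. If we keep $k$ of the indices $a$ and replace the sets by $k$-large subsets, we get a $k$-fan.

\begin{lemma}\label{fans}
\hfill
\begin{itemize}
\item[(a)] For every heavy $Y$ and every $K$, the set of vertices $z$ such that some $K$-fan in $Y$ has $P_1,\ldots,P_K\subseteq N(z)$ is heavy.
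\item[(b)] There are a typical $X_0$ and a $K_0$ such that $X_0$ never contains all the sets $Q_{a,v}$ of a $K_0$-fan together with a $K_0$-large set $W$ that is complete to all of them.
\end{itemize}
\end{lemma}

\begin{proof}
If $p\ge1$, then the set in (a) contains $D(\ell,K,Y\cap Y_1)$, which is heavy. If $p=0$, we use richness twice. The set $Y'=\{v\in Y:N(v)\cap Y\text{ is $K$-large}\}$ is heavy, and so is the set of those $z$ for which $N(z)\cap Y'$ is $K$-large. For such a $z$ take $P_a=N(z)\cap Y'$ and $Q_{a,v}=N(v)\cap Y$.

If $p=0$ or $\ell=1$, then (b) follows from Lemma~\ref{refine}(b), where we may assume $K_0\ge p+1$. Indeed, choosing one set $Q_{a,v}$ for each $a\le p+1$ gives the root nodes of $p+1$ pairwise anticomplete templates. If $\ell\ge2$, take $K_0=K_1$ and $X_0=V\setminus D(\ell-1,K_1,Y_1)$. Then not even a single vertex of $X_0$ is complete to all the sets $Q_{a,v}$.
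\end{proof}

\begin{proof}[Proof of Lemma~\ref{step}]
The scale $\lambda$, on $m$-tuples say, is sparse and carries $B_0,\ldots,B_j$ with maps $\gamma_0,\ldots,\gamma_j$. Choose a typical $X$ and a $K_0\ge2$ that witness both of these facts and also Lemma~\ref{fans}(b). By Lemma~\ref{buffer} there are a heavy $Y^*$ and a typical $X^*\subseteq Y^*$ such that the vertices of $X^*$ and their neighbors in $Y^*$ lie in $X$.

For each $I\subseteq\{1,\ldots,m\}$ we define a scale $\lambda_I$ on $2m$-tuples, which we write as pairs $(\varphi,\psi)$ of $m$-tuples. A set $\Theta$ is $K$-large for $\lambda_I$ if there are
\begin{itemize}
\item a $K$-fan in $Y^*$, with sets $P_a$ and $Q_{a,v}$,
\item for each $a$, a $K$-large set $\Phi_a$ of $m$-tuples with heads in $P_a$, and
\item for each $\varphi\in\Phi_a$, with head $v$, a $K$-large set $\Psi_{a,\varphi}$ of $m$-tuples with heads in $Q_{a,v}$,
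\end{itemize}
such that for all these $a$ and $\varphi$ and all $\psi\in\Psi_{a,\varphi}$ we have $(\varphi,\psi)\in\Theta$ and
\begin{equation}\label{pattern}
\{i:\text{the head of $\varphi$ is adjacent to the $i$-th entry of }\psi\}=I.
\end{equation}

Conditions (S1) and (S2) are inherited from $\lambda$, and (S3) holds with the bound $Ks(K)^2$. For (S4), let $K'=\max\{qK,r(K,q)\}$ and color a $K'$-large $\Theta$ with $q$ colors. First shrink every $\Psi_{a,\varphi}$ to a $K$-large set on which the color of $(\varphi,\psi)$ is constant. Then shrink every $\Phi_a$ to a $K$-large set on which this color is constant. Finally keep $K$ indices $a$ with the same color. Thus $\lambda_I$ is a scale.

\medskip\noindent\emph{Some $\lambda_I$ is rich.}
Otherwise there are a heavy $Y$ and a $K$ for which the set
$$E=\{z:N(z)\cap Y\text{ is $K$-large for some }\lambda_I\}$$
is light. Define $K'$ as above with $q=2^m$. Suppose that a $K'$-fan in $Y\cap Y^*$ has all its sets $P_a$ in $N(z)$. Let $\Phi_a$ and $\Psi_{a,\varphi}$ consist of all tuples with heads in $P_a$ and $Q_{a,v}$, respectively. Color $(\varphi,\psi)$ by the left side of \eqref{pattern}. The three steps above show that $z\in E$. By Lemma~\ref{fans}(a), $E$ is heavy, a contradiction.

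Fix an $I$ for which $\lambda_I$ is rich. We have $1\in I$, since $Q_{a,v}\subseteq N(v)$. Observe also that if $\Theta$ is large for $\lambda_I$ and has all heads in $X^*$, then the sets $\Phi_a$ and $\Psi_{a,\varphi}$ witnessing this have all heads in $X$.

\medskip\noindent\emph{The scale $\lambda_I$ is sparse.}
Let $\Theta$ and $\Theta'$ be $K_0$-large with all heads in $X^*$, and suppose that a layer of $\Theta$ is complete to a layer of $\Theta'$. For $i\le m$, layer $i$ of $\Theta$ contains layer $i$ of every $\Phi_a$, and layer $m+i$ contains layer $i$ of every $\Psi_{a,\varphi}$. The same holds for $\Theta'$. As $\lambda$ is sparse, the indices of the two complete layers belong to $\{1,m+1\}$.

Suppose that one of them, say the one of $\Theta$, is $m+1$. The layer of $\Theta'$ contains a $K_0$-large set $W\subseteq X$. Take the first layers of the sets $\Phi_a$, and for each head $v$ of $\Phi_a$ take the first layer of one set $\Psi_{a,\varphi}$ where $\varphi$ has head $v$. These sets form a $K_0$-fan, which together with $W$ contradicts Lemma~\ref{fans}(b). So both indices are $1$.

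\medskip\noindent\emph{The scale $\lambda_I$ carries a longer sequence.}
Define $B_{j+1}$ by joining its root to a vertex $x$ of the copy of $B_i$ exactly if $\gamma_i(x)\in I$. Since $1\in I$, the sequence $B_0,\ldots,B_{j+1}$ is binomial. Let $\gamma_{j+1}$ send the root to $1$, and send a vertex $x$ of the copy of $B_i$ to $m+\gamma_i(x)$.

By Ramsey's theorem there is an $M$ such that every graph on $M$ vertices has a clique of size $\kappa+1$ or an independent set of size $j+2$. Let $K$ be given by Lemma~\ref{ramsey} for $\lambda$, $K_0$ and $M$. Let $\Theta$ be $K$-large for $\lambda_I$ with all heads in $X^*$. The set $\Phi_1$ provides the required copies of $B_0,\ldots,B_j$.

To find $B_{j+1}$, fix $\varphi\in\Phi_1$ with head $v$, and apply Lemma~\ref{ramsey} to $M$ copies of $\Psi_{1,\varphi}$. We get $M$ subsets that are $K_0$-large and have all heads in $X$. As $\lambda$ is sparse, any two of them either have anticomplete supports or have complete first layers. The input has no clique of size $\kappa+1$, so $j+2$ of them have pairwise anticomplete supports. The vertex $v$ is adjacent to all their heads, and therefore lies in none of these supports.

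Choose induced copies of $B_0,\ldots,B_j$ in $j+1$ of these supports, one in each, with the vertices in the layers prescribed by the maps $\gamma_i$. By \eqref{pattern}, these copies and $v$ induce $B_{j+1}$. Its vertices lie in the layers of $\Theta$ prescribed by $\gamma_{j+1}$.
\end{proof}

This completes the proof of Theorem~\ref{upper}.

As is usual for this problem, we placed no computational restriction on online algorithms. However, the algorithm in Theorem~\ref{competitive} can be taken to be computable. Every construction in this section involves only finite searches in the current input and its initial segments. So the proof works verbatim if algorithms, rules and, for each $K$, the property of being $K$-large are required to be primitive recursive. Now list all pairs consisting of a primitive recursive program and a number $c$. Run the current program, with a fresh palette, on the vertices that arrived since it was started. When it proposes an improper color or a color larger than $c$, pass that vertex to the next pair. On a graph in $\C_k$ this procedure never gets past the first pair that is correct for $\C_k$.

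\end{document}
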